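\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\LL}{\mathcal L}
\newcommand{\Lci}{\mathcal L^{\mathrm{ci}}_\kappa}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\At}{\mathrm{At}}
\newcommand{\emb}{\mathsf{emb}}
\newcommand{\str}{\mathsf{str}}
\DeclareMathOperator{\cf}{cf}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Countable chains and interpolation in infinitary logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa$ be a singular strong limit cardinal of countable cofinality. We prove that the chain independent formulas of $\LL_{\kappa^+\kappa}$ form a logic with Craig's interpolation property. This logic contains $\LL_{\kappa^+\omega}$, and so solves Problem~1.4 of Shelah's \emph{Nice infinitary logics}. It has an explicit normal form, and it defines exactly the invariant Borel classes of structures of size $\kappa$. As $\kappa$ varies, these logics exhaust Shelah's $\LL^1_\lambda$, which thereby acquires a syntax. In the constructible universe, there is a logic with interpolation between $\LL_{\lambda^+\omega}$ and $\LL_{\infty\lambda^+}$ if and only if $\lambda$ has countable cofinality.
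\end{abstract}
\maketitle

\section*{Introduction}
Infinitely long quantifiers do not get along with countable chains. Beke and Rosick\'y \cite{BR} describe $\LL_{\infty\lambda}$-elementary embeddings without reference to a language, prove that they are closed under $\lambda$-directed colimits, and raise the question of what happens for fragments. For uncountable $\lambda$, unions of $\omega$-chains are outside the scope of their theorem, and necessarily so: the union of a chain of end extensions of linear orders has countable cofinality, however saturated the orders are. This paper is about the part of infinitary logic that countable chains do respect. That part turns out to have interpolation.

Interpolation is rare among infinitary logics. It holds for $\LL_{\omega_1\omega}$ by L\'opez-Escobar \cite{LE}, and it fails for $\LL_{\lambda^+\omega}$ when $\lambda$ is uncountable. Malitz \cite{Mal} showed that interpolants for $\LL_{\lambda^+\omega}$ can be found in $\LL_{(2^\lambda)^+\lambda^+}$. Chang \cite{Ch} showed that $\LL_{\kappa^+\kappa}$ suffices for $\LL_{\kappa^+\omega}$ when $\kappa$ is a strong limit of cofinality $\omega$. The larger logics fail interpolation in turn, and it is an old question whether these theorems are explained by an intermediate logic that contains its own interpolants. Shelah \cite{Sh1} answered it in the limit. For $\lambda=\beth_\lambda$ he defined, through a game, a logic $\LL^1_\lambda$ with interpolation lying between $\bigcup_{\mu<\lambda}\LL_{\mu\omega}$ and $\bigcup_{\mu<\lambda}\LL_{\mu\mu}$. He left the question for a single cardinal as \cite[Problem~1.4]{Sh1}:
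\begin{quote}
If $\kappa$ is a singular strong limit cardinal of cofinality $\omega$, is there a logic with interpolation between $\LL_{\kappa^+\omega}$ and $\LL_{\kappa^+\kappa}$?
\end{quote}
D\v{z}amonja and V\"a\"an\"anen \cite{DV} gave a partial solution by changing the notion of model to Karp's chain models \cite{Ka}, for which interpolation is due to Cunningham \cite{Cu}. They also singled out the sentences whose truth does not depend on the chain. A second difficulty, noted in \cite{Sh1} and taken up in \cite{DV,KVV}, is that $\LL^1_\lambda$ comes without a syntax.

Write $\Lci$ for the set of chain independent formulas of $\LL_{\kappa^+\kappa}$, with their ordinary meaning in ordinary structures. The following statements are proved in Theorems~\ref{craig}, \ref{borel}, \ref{shelah} and \ref{optimal}, and in Cor.~\ref{normal}. All of them are theorems of ZFC.
\begin{itemize}
\item $\Lci$ has interpolation. It contains $\LL_{\kappa^+\omega}$, is closed under conjunctions of size $\kappa$, substitution and relativization, and has the L\"owenheim--Skolem property down to $\kappa$. So Shelah's problem has a positive answer.
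\item A class of structures of size at most $\kappa$ is definable in $\Lci$ if and only if it is Borel and closed under isomorphism.
\item Every sentence of $\Lci$ is equivalent to a \textsl{normal} one. Normal sentences are generated by a formation rule with no semantic side condition.
\item $\LL^1_\lambda$ is the union of the logics $\Lci$ with $\kappa<\lambda$. Thus normal sentences are a syntax for $\LL^1_\lambda$.
\item If $\cf\lambda>\omega$ and some logic between $\LL_{\lambda^+\omega}$ and $\LL_{\infty\lambda^+}$ has interpolation, then $\lambda^+$ is inaccessible in $L$.
\end{itemize}
The first two items say that $\Lci$ stands to $\kappa$ as $\LL_{\omega_1\omega}$ stands to $\omega$. One consequence is a uniform reduction theorem for functors preserving directed colimits, in the spirit of Feferman \cite{F} and \cite{BR}.

The proof combines known devices. The approximations to game sentences go back to Vaught \cite{V} and, at cofinality $\omega$, to Makkai \cite{Mak}. Deadlines are the mechanism of Shelah's game. Borel and analytic sets at these cardinals are studied at length by Dimonte and Motto Ros \cite{DM}; the little we need is proved below. An interpolant produced by these methods depends, in general, on the chain. The point of this paper is that one can pass from any sentence $\theta$ to a sentence that holds under \textsl{every} chain as soon as $\theta$ holds under \textsl{some} chain, without losing separation. Repeating this $\omega$ times and taking the disjunction removes the dependence. That last step imitates the classical proof of the invariant separation theorem, cf.\ \cite[14.14]{Ke}.

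Sections~\ref{chains} and \ref{analytic} set up chains and analytic classes. Section~\ref{separation} contains the main argument, Section~\ref{elementary} treats $\LL^1_\lambda$, and Section~\ref{uncountable} treats the remaining cardinals.

\section{Chains}\label{chains}
Until the end of Section~\ref{elementary}, $\kappa$ is an uncountable strong limit cardinal of cofinality $\omega$, and $\kappa_0<\kappa_1<\cdots$ are infinite cardinals with supremum $\kappa$. We put $\kappa_{-1}=0$. A set is \textsl{small} if it has fewer than $\kappa$ elements. The functions between two small sets form a small set.

Signatures are finitary, single-sorted and of size at most $\kappa$. Functions and constants are identified with their graphs, and structures are non-empty. Formulas of $\LL_{\kappa^+\kappa}$ are built from atomic ones by negation, disjunctions of at most $\kappa$ formulas, and existential quantification over small sets of variables. Each formula has a small set of free variables, and has at most $\kappa$ subformulas.

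\begin{defn}
A \textsl{chain} on a structure $M$ is a sequence $\C=(C_n)_{n<\omega}$ of subsets $C_0\subseteq C_1\subseteq\cdots$ with union $M$. It is \textsl{small} if every $C_n$ is small. A tuple is \textsl{bounded} if it lies in a single $C_n$. For bounded $\bar a$, the relation $(M,\C)\models\phi(\bar a)$ is defined by the usual clauses, except that quantifiers range over bounded tuples only.
\end{defn}

Finite tuples are always bounded. The constant chain $C_n=M$ gives ordinary satisfaction.

\begin{defn}
A formula $\phi(\bar x)$ with finitely many free variables is \textsl{chain independent} if
\[ (M,\C)\models\phi(\bar a)\iff M\models\phi(\bar a) \]
for all $M$, all $\bar a$ in $M$ and all chains $\C$ on $M$. We denote by $\Lci$ the set of chain independent formulas of $\LL_{\kappa^+\kappa}$.
\end{defn}

Nothing is required of the subformulas of $\phi$.

\begin{prop}\label{closure}
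$\Lci$ contains the formulas of $\LL_{\kappa^+\omega}$ with finitely many free variables. It is closed under negation, under $\exists x$, and under disjunctions of at most $\kappa$ formulas with finitely many free variables in all. It is also closed under substituting its formulas for relation symbols, and under relativization to its formulas.
\end{prop}

\begin{proof}
Only the last sentence needs comment. A formula of $\Lci$ defines the same relation under every chain. So the result of a substitution in $\phi$ is evaluated in $(M,\C)$ by evaluating $\phi$, under $\C$, in a structure that does not depend on $\C$. For relativization, note also that $\C$ restricts to a chain on any subset, and that a tuple from the subset is bounded in one chain if and only if it is bounded in the other.
\end{proof}

\begin{exam}
The sentence $\exists(x_i)_{i<\omega_1}\bigwedge_{i\neq j}x_i\neq x_j$ is chain independent, since a chain on an uncountable set has an uncountable term. So $\Lci$ is strictly stronger than $\LL_{\kappa^+\omega}$. The sentence $\exists(x_n)_{n<\omega}\bigwedge_n x_{n+1}<x_n$ is not chain independent: it fails in the negative integers under a chain of finite sets.
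\end{exam}

We need a L\"owenheim--Skolem theorem that takes care of two chains at once.

\begin{lemma}\label{LS}
Let two chains on $M$ be given. Let $\F$ be a set of at most $\kappa$ formulas of $\LL_{\kappa^+\kappa}$, closed under subformulas, and let $F_n$, $n<\omega$, be functions sending small subsets of $M$ to small subsets of $M$. There are small sets $S_0\subseteq S_1\subseteq\cdots$ with $F_n(S_n)\subseteq S_{n+1}$, whose union $M'$ has the following property. If $\C$ is either of the given chains and $\C'=(S_n\cap C_n)_n$, then $(M',\C')$ and $(M,\C)$ satisfy the same formulas of $\F$ under every assignment that is bounded in $\C'$.
\end{lemma}

\begin{proof}
Write $\F$ as an increasing union of sets $\F_n$ of size at most $\kappa_n$, such that each formula in $\F_n$ has at most $\kappa_n$ variables that are free or bound by its outermost quantifier. Let $S_0$ be a singleton. Form $S_{n+1}$ from $S_n\cup F_n(S_n)$ as follows. For each of the two chains $\C$, each $\exists\bar y\,\psi\in\F_n$, and each $\bar a$ in $S_n\cap C_n$ with $(M,\C)\models\exists\bar y\,\psi(\bar a,\bar y)$, add the entries of one $\C$-bounded witness. Then $S_{n+1}$ is small.

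A witness added for $\C$ lies in some $S_{n+1}\cap C_m$, so it is bounded in $\C'$. Every tuple bounded in $\C'$ is bounded in $\C$. The claim follows by induction on formulas.
\end{proof}

The chains $\C'$ are small, and $|M'|\leq\kappa$. By a suitable choice of the $F_n$ we can make $M'$ contain any given set of size at most $\kappa$.

\begin{cor}\label{LSci}
In Lemma~\ref{LS}, the structures $M'$ and $M$ agree on every formula of $\F\cap\Lci$. In particular, every satisfiable sentence of $\Lci$ has a model of size at most $\kappa$. \qed
\end{cor}

\section{Analytic classes}\label{analytic}
\begin{defn}
Let $|S|\leq\kappa$. A subset of $2^S$ is \textsl{Borel} if it is defined by a propositional formula, built from variables $s\in S$ by negation and disjunctions of at most $\kappa$ formulas. It is \textsl{analytic} if it is the projection of a Borel subset of $2^{S'}$, for some $S'\supseteq S$ of size at most $\kappa$.
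\end{defn}

Any condition that involves only a small set of coordinates is Borel. So these are the $\kappa^+$-Borel sets of the bounded topology. By a \textsl{branch} of a tree with levels $T_n$ we mean an increasing sequence $(t_n)_{n<\omega}$ with $t_n\in T_n$.

\begin{lemma}\label{tree}
Let $A\subseteq2^S$ be analytic, and write $S$ as an increasing union of small sets $S_n$. There is a tree $T$ with small levels $T_n$, together with functions $x_t:S_n\to2$ for $t\in T_n$ that increase along $T$, such that
\[ A=\Big\{\,\bigcup_n x_{t_n}\;\Big|\;(t_n)\text{ is a branch of }T\,\Big\}. \]
\end{lemma}

\begin{proof}
Let $A$ be the projection of the set defined by $\Phi$. Let $U$ consist of the variables in $S'$ and the subformulas of $\Phi$. Write $U$ as an increasing union of small sets $U_n$ with $U_n\cap S=S_n$. Let $T_n$ be the set of pairs of functions $u:U_n\to2$ and $d:U_n\to\omega$ that satisfy the following conditions, whenever the formulas to which $u$ is applied lie in $U_n$:
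\begin{itemize}
\item $u(\Phi)=1$, \ $u(\neg\Psi)=1-u(\Psi)$, \ and $u(\bigvee_i\Psi_i)\geq u(\Psi_j)$;
\item if $\Psi=\bigvee_i\Psi_i$, $u(\Psi)=1$ and $d(\Psi)\leq n$, then $u(\Psi_j)=1$ for some $\Psi_j\in U_{d(\Psi)}$.
\end{itemize}
Order these pairs by extension, and let $x_{(u,d)}$ be the restriction of $u$ to $S_n$. Along a branch, the union of the $u$'s obeys the truth tables and makes $\Phi$ true. Conversely, a valuation that makes $\Phi$ true gives a branch, if $d(\Psi)$ is chosen so that $U_{d(\Psi)}$ contains a true disjunct of each true disjunction $\Psi$.
\end{proof}

We call $T$ a \textsl{tree for $A$}. The number $d(\Psi)$ is a deadline. Its purpose is to replace a choice among $\kappa$ possibilities by two small choices.

Fix a signature $\tau$. Let $\At$ be the set of atomic $\tau$-formulas, including equations, in the variables $v_i$, $i<\kappa$. Write it as an increasing union of small sets $\At_n$. A \textsl{code} is an $x\in2^{\At}$ for which the true equations define an equivalence relation on $\kappa$ that is respected by all atomic formulas. The codes form a Borel set. A code $x$ determines a structure $M_x$, whose elements are the equivalence classes $[i]$. It also determines a small chain $\C_x$ on $M_x$, with terms $\{[i]\mid i<\kappa_n\}$. For a sentence $\theta$ of $\LL_{\kappa^+\kappa}$, put
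\[ B_\theta=\{\,x\mid (M_x,\C_x)\models\theta\,\}. \]
If $P$ is a unary symbol of a signature $\tau^+\supseteq\tau$, and $N$ is a $\tau^+$-structure in which $P$ is non-empty, let $N_P$ be the $\tau$-structure induced on $P$.

\begin{lemma}\label{codes}
$(i)$ $B_\theta$ is Borel. $(ii)$ Every structure with a small chain is isomorphic to some $M_x$, in such a way that a tail of the chain becomes a subsequence of $\C_x$. In particular, the two chains have the same bounded tuples. $(iii)$ If $A$ is an analytic set of codes, then so is $\{x\mid M_x\cong M_y\text{ for some }y\in A\}$. The same holds with $(M_y)_P$ in place of $M_y$, if $A$ consists of $\tau^+$-codes.
\end{lemma}

\begin{proof}
$(i)$ The bounded tuples of $M_x$ are the tuples $([w(i)])_i$, where $w$ takes values in some $\kappa_m$. For a small index set there are at most $\kappa$ such $w$. So replacing each existential quantifier by a disjunction over the functions $w$ turns $\theta$ into a propositional formula that defines $B_\theta$ among the codes.

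$(ii)$ We may assume that $C_0$ is non-empty. Choose $m_0<m_1<\cdots$ with $|C_n|\leq\kappa_{m_n}$, and put $m_{-1}=-1$. Enumerate the structure by mapping $\kappa_{m_n}\setminus\kappa_{m_{n-1}}$ onto $C_n$, and let $x$ be the atomic diagram of this enumeration.

$(iii)$ An isomorphism is described by a relation $\rho\subseteq\kappa\times\kappa$ with the following properties: its domain is $\kappa$; its range is $\kappa$, respectively the set of $j$ with $y(P(v_j))=1$; and tuples related by $\rho$ satisfy the same atomic $\tau$-formulas according to $x$ and to $y$. These conditions are Borel in $(x,y,\rho)$.
\end{proof}

\begin{defn}
Let $K$ be a class of structures of size at most $\kappa$, closed under isomorphism. $K$ is \textsl{Borel}, respectively \textsl{analytic}, if $\{x\mid M_x\in K\}$ is.
\end{defn}

If $\theta\in\Lci$, then $B_\theta$ consists of all codes of models of $\theta$. So the models of $\theta$ of size at most $\kappa$ form a Borel class.

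\begin{prop}\label{bound}
Let $\theta$ be a sentence of $\Lci$ in all of whose models the relation $<$ is well-founded. Then the heights of $<$ in the models of size at most $\kappa$ are bounded below $\kappa^+$.
\end{prop}

\begin{proof}
Let $T$ be a tree for $B_\theta$. Consider the tuples $(t,i_0,\dots,i_n)$, where $t\in T_n$, $i_k<\kappa$, and $x_t$ assigns the value $0$ to none of the formulas $v_{i_{k+1}}<v_{i_k}$. Ordered by extension, they form a tree of size at most $\kappa$. A branch would give a model of $\theta$ with an infinite descending sequence. So this tree has a rank function bounded by some $\alpha<\kappa^+$. If $x\in B_\theta$ comes from the branch $(t_n)$, then each sequence $[i_0]>\dots>[i_n]$ in $M_x$ gives a node $(t_n,i_0,\dots,i_n)$. Hence every element of $M_x$ has rank at most $\alpha$.
\end{proof}

In particular, well-order is not definable in $\Lci$, even with the help of extra symbols. So $\Lci$ is strictly weaker than $\LL_{\kappa^+\kappa}$.

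\section{Separation and interpolation}\label{separation}
Let $T$ be a tree for an analytic set $A$ of codes. We will write down sentences that approximate the statement that a structure is isomorphic to $M_x$ for some $x\in A$.

Think of an opponent who lists elements $y_j$, $j<\kappa$, one block at a time. We have to produce a branch of $T$ and elements $z_i$, $i<\kappa$, that realize the corresponding code and include all the $y_j$. Since only bounded tuples may be played, we are allowed to postpone both tasks. The function $g$ below says by when $z_i$ will be played. The function $h$ says by when $y_j$ will be identified with some $z_{k(j)}$.

\begin{defn}\label{record}
A \textsl{record} of length $n\geq0$ is a quadruple $r=(t,g,h,k)$, where $t\in T_n$, $g$ and $h$ are functions $\kappa_n\to\omega$, and $k$ is a function $E_r\to D_r$. Here
\[ D_r=\{i<\kappa_n\mid g(i)\leq n\},\qquad E_r=\{j<\kappa_n\mid h(j)\leq n\}. \]
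There is also an empty record, of length $-1$, for which $D_r=E_r=\emptyset$. A \textsl{successor} of $r$ is a record of length $n+1$ that extends $r$ in each component.

Let $\delta_r$ be the conjunction of the following formulas:
\begin{itemize}
\item $y_j=z_{k(j)}$, for $j\in E_r$;
\item for each $a\in\At_n$ involving only variables $v_i$ with $i\in D_r$, the formula $a(\bar z)$ if $x_t(a)=1$, and $\neg a(\bar z)$ if $x_t(a)=0$.
\end{itemize}
For the empty record, $\delta_r$ is the empty conjunction. By recursion on $\alpha<\kappa^+$ put
\[ \sigma^\alpha_r\;=\;\delta_r\wedge\bigwedge_{\beta<\alpha}\;\forall(y_j)_{\kappa_n\leq j<\kappa_{n+1}}\;\bigvee_{r'}\;\exists(z_i)_{i\in D_{r'}\setminus D_r}\;\sigma^\beta_{r'}, \]
where $n$ is the length of $r$, and $r'$ ranges over the successors of $r$. Write $\sigma^\alpha(T)$ for the sentence that belongs to the empty record.
\end{defn}

The records of a given length form a small set, so all these formulas belong to $\LL_{\kappa^+\kappa}$. Every conjunct of $\delta_r$ is a conjunct of $\delta_{r'}$ for each successor $r'$.

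\begin{lemma}\label{approx}
$(i)$ If $x\in A$, then $(M_x,\C)\models\sigma^\alpha(T)$ for every $\alpha<\kappa^+$ and \textsl{every} chain $\C$ on $M_x$. $(ii)$ Let $A'$ be an analytic set of codes such that $M_x\not\cong M_{x'}$ for all $x\in A$ and $x'\in A'$. Then there is $\alpha<\kappa^+$ such that $B_{\sigma^\alpha(T)}$ is disjoint from $A'$.
\end{lemma}

\begin{proof}
$(i)$ Let $x$ come from the branch $(t_n)$. For $i<\kappa$, let $G(i)$ be the least $m$ such that $i<\kappa_m$ and $[i]\in C_m$. For each $b\in M_x$ choose an index $\iota(b)$ with $[\iota(b)]=b$. To a tuple $\bar b=(b_j)_{j<\kappa_n}$ associate $r(\bar b)=(t_n,g,h,k)$, where
\[ g(i)=G(i),\qquad h(j)=G(\iota(b_j)),\qquad k(j)=\iota(b_j). \]
This is a record. Indeed, if $h(j)\leq n$, then $\iota(b_j)<\kappa_n$ and $G(\iota(b_j))\leq n$, so $k(j)\in D_{r(\bar b)}$.

The elements $[i]$ with $i\in D_{r(\bar b)}$ lie in $C_n$. The assignment $y_j=b_j$, $z_i=[i]$ satisfies $\delta_{r(\bar b)}$. Extending $\bar b$ by the next block replaces $r(\bar b)$ by a successor. By induction on $\alpha$, it follows that this assignment satisfies $\sigma^\alpha_{r(\bar b)}$ in $(M_x,\C)$, for all $n\geq-1$ and all bounded $\bar b$. The case $n=-1$ is the claim.

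$(ii)$ Let $T'$ be a tree for $A'$. An \textsl{attempt} of length $n$ is a triple $(t',r,w)$, where $t'\in T'_n$, $r$ is a record of length $n$, and $w$ maps $D_r$ into some $\kappa_m$. We require that no conjunct of $\delta_r$ be made false by $x_{t'}$ when $v_j$ is substituted for $y_j$ and $v_{w(i)}$ for $z_i$. There is also an empty attempt, of length $-1$. Successors are defined componentwise. There are at most $\kappa$ attempts.

Suppose there were an infinite sequence of successive attempts starting with the empty one. It would give codes $x\in A$ and $x'\in A'$, and functions $w,k:\kappa\to\kappa$. Each conjunct of each $\delta_r$ in the sequence persists, and is eventually evaluated by some $x_{t'}$. So it is true in $M_{x'}$ under $y_j=[j]$, $z_i=[w(i)]$. Every $i<\kappa$ eventually belongs to $D_r$, so $[i]\mapsto[w(i)]$ is an embedding $M_x\to M_{x'}$. Every $j<\kappa$ eventually belongs to $E_r$, so $[j]=[w(k(j))]$ and the embedding is onto. This contradicts the assumption.

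Hence the attempts that can be reached from the empty one have ranks, which are ordinals below $\kappa^+$. Let $x'\in A'$ come from the branch $(t'_n)$. We claim that a reachable attempt $(t'_n,r,w)$ has rank at least $\alpha$ whenever $(M_{x'},\C_{x'})\models\sigma^\alpha_r$ under $y_j=[j]$, $z_i=[w(i)]$. Argue by induction on $\alpha$, and let $\beta<\alpha$. The tuple $([j])_{\kappa_n\leq j<\kappa_{n+1}}$ is bounded. So there are a successor $r'$ of $r$ and bounded values of the new variables $z_i$ that satisfy $\sigma^\beta_{r'}$. Being bounded, these values are given by an extension $w'$ of $w$ with range in some $\kappa_m$. Since $\delta_{r'}$ is true, $(t'_{n+1},r',w')$ is an attempt, and it has rank at least $\beta$ by the induction hypothesis. This proves the claim.

Any $\alpha$ greater than the rank of the empty attempt is now as required.
\end{proof}

\begin{defn}\label{diamond}
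Let $\theta$ be any sentence of $\LL_{\kappa^+\kappa}$. Let $T_\theta$ be the tree for $B_\theta$ constructed in the proofs of Lemmas~\ref{codes}$(i)$ and \ref{tree}, and put $\Diamond_\alpha\theta=\sigma^\alpha(T_\theta)$. A \textsl{normal sentence} is one of the form
\[ \bigvee_{n<\omega}\theta_n,\qquad\text{where }\theta_0=\theta\text{ and }\theta_{n+1}=\Diamond_{\alpha_n}\theta_n, \]
for arbitrary $\theta$ and arbitrary ordinals $\alpha_n<\kappa^+$.
\end{defn}

The passage from $\theta$ to $\Diamond_\alpha\theta$ is a manipulation of formulas and does not refer to their truth in any structure. Its only further input is a way of writing certain sets of formulas as increasing unions of small sets. Any choice will do.

\begin{prop}\label{someall}
Let $\C$ and $\D$ be chains on a structure $M$ of any size. If $(M,\C)\models\theta$, then $(M,\D)\models\Diamond_\alpha\theta$. Consequently, every normal sentence is chain independent.
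\end{prop}

\begin{proof}
By Lemma~\ref{LS}, a counterexample would give one in which both chains are small. By Lemma~\ref{codes}$(ii)$ we may then assume that $M=M_x$ and $\C=\C_x$. So $x\in B_\theta$, and Lemma~\ref{approx}$(i)$ applies.

If $\bigvee_n\theta_n$ holds under one chain, then some $\theta_n$ holds under that chain, and so $\theta_{n+1}$ holds under all chains.
\end{proof}

\begin{thm}\label{separate}
Let $K$ and $K'$ be disjoint analytic classes of $\tau$-structures. There is a normal $\tau$-sentence that is true in all members of $K$ and false in all members of $K'$.
\end{thm}

\begin{proof}
Let $A$ and $A'$ be the sets of all codes of members of $K$ and of $K'$, and let $T$ be a tree for $A$. By Lemma~\ref{approx}, there is a sentence $\theta_0=\sigma^\alpha(T)$ that is true in all members of $K$ and satisfies $B_{\theta_0}\cap A'=\emptyset$.

Suppose that $\theta_n$ has been found with $B_{\theta_n}\cap A'=\emptyset$. The set $A'$ contains \textsl{all} codes of members of $K'$. Hence no $M_x$ with $x\in B_{\theta_n}$ is isomorphic to a member of $K'$. Apply Lemma~\ref{approx}$(ii)$ to the Borel set $B_{\theta_n}$ and its tree $T_{\theta_n}$. This gives $\alpha_n<\kappa^+$ such that $\theta_{n+1}=\Diamond_{\alpha_n}\theta_n$ again satisfies $B_{\theta_{n+1}}\cap A'=\emptyset$.

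The normal sentence $\Theta=\bigvee_n\theta_n$ is true in the members of $K$, because $\theta_0$ is. If $x\in A'$, then $\Theta$ is false in $(M_x,\C_x)$. By Prop.~\ref{someall}, it is false in $M_x$.
\end{proof}

\begin{cor}\label{normal}
A sentence of $\LL_{\kappa^+\kappa}$ is equivalent to a sentence of $\Lci$ if and only if it is equivalent to a normal sentence.
\end{cor}

\begin{proof}
Normal sentences belong to $\Lci$. Given $\phi\in\Lci$, let $\Theta$ be a normal sentence separating its models from its non-models of size at most $\kappa$. The sentence $\neg(\phi\leftrightarrow\Theta)$ has no model of size at most $\kappa$, so it has no model at all by Cor.~\ref{LSci}.
\end{proof}

Call a class of $\tau$-structures \textsl{projective} if it consists of the structures isomorphic to $N_P$, where $N$ ranges over the models of a sentence of $\Lci$ in a larger signature that implies $\exists x\,P(x)$.

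\begin{thm}\label{craig}
Any two disjoint projective classes of $\tau$-structures are separated by a $\tau$-sentence of $\Lci$. In particular, if $\phi,\psi\in\Lci$ and $\phi\models\psi$, then there is $\Theta\in\Lci$, containing only symbols common to $\phi$ and $\psi$, with $\phi\models\Theta$ and $\Theta\models\psi$.
\end{thm}

\begin{proof}
Let $\phi$ and $\phi'$ define the two classes. The structures isomorphic to $N_P$, where $N\models\phi$ and $|N|\leq\kappa$, form an analytic class by Lemma~\ref{codes}. The same goes for $\phi'$. Let $\Theta$ separate these two analytic classes, and let $\Theta^P$ be its relativization to $P$. The sentences $\phi\wedge\neg\Theta^P$ and $\phi'\wedge\Theta^P$ belong to $\Lci$ and have no models of size at most $\kappa$. By Cor.~\ref{LSci} they have no models, so $\Theta$ separates the given classes.

For the last statement, apply this to the reducts of the models of $\phi$ and of $\neg\psi$ to their common signature.
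\end{proof}

Together with Prop.~\ref{closure}, this solves Shelah's problem. Since $P$ may be a proper subset, the theorem also covers many-sorted signatures, with sorts read as unary predicates. Beth's definability theorem follows as usual.

\begin{thm}\label{borel}
Let $K$ be a class of structures of size at most $\kappa$, closed under isomorphism, and let $K'$ be its complement among such structures. The following are equivalent:
\begin{enumerate}
\item $K$ is the class of models of size at most $\kappa$ of a sentence of $\Lci$;
\item $K$ is Borel;
\item $K$ and $K'$ are analytic;
\item each of $K$ and $K'$ is the class of reducts of the models of a sentence of $\LL_{\kappa^+\omega}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2) and (4)$\Rightarrow$(3) follow from Lemma~\ref{codes}, (2)$\Rightarrow$(3) is trivial, and (3)$\Rightarrow$(1) is Theorem~\ref{separate}. For (3)$\Rightarrow$(4), add constants $c_i$, $i<\kappa$, that enumerate the structure, and nullary relation symbols for the coordinates removed by the projection. The defining propositional formula then becomes a sentence of $\LL_{\kappa^+\omega}$.
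\end{proof}

By (4), any logic with interpolation that contains $\LL_{\kappa^+\omega}$ is at least as strong as $\Lci$ on structures of size at most $\kappa$.

As in \cite{BR}, write $\emb(\tau)$ for the category of $\tau$-structures and embeddings, and $\str(\tau)$ for the category of $\tau$-structures and homomorphisms.

\begin{cor}
Let $\tau$ be a small relational signature. Let $F:\emb(\tau)\to\str(\tau')$ be a functor that preserves directed colimits and takes finite structures to structures of size at most $\kappa$. For every $\tau'$-sentence $\psi$ of $\Lci$ there is a $\tau$-sentence $\psi^F$ of $\Lci$ such that, for all $M$, we have $F(M)\models\psi$ if and only if $M\models\psi^F$.
\end{cor}

\begin{proof}
For each $\tau$-structure $A$ on a finite ordinal and each $b\in F(A)$, introduce a function symbol $f_{A,b}$. There are at most $\kappa$ of these. The intended value of $f_{A,b}$ at an embedding $\bar x:A\to M$ is $F(\bar x)(b)$.

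The structure $F(M)$ is the directed colimit of the values of $F$ at the finite substructures of $M$. So a sentence of $\LL_{\kappa^+\omega}$ can say that a predicate $Q$ carries a copy of the value of $F$ at the structure on $P$. It says that $Q$ is the set of these values of the $f_{A,b}$, and that an atomic formula holds of such values exactly when it holds at some finite stage of the colimit. Conjoining this sentence with $\psi^Q$, respectively with $\neg\psi^Q$, shows that $\{M\mid F(M)\models\psi\}$ and its complement are projective. Apply Theorem~\ref{craig}.
\end{proof}

\section{Elementary chains}\label{elementary}
We first record the Tarski--Vaught theorem for $\Lci$. It applies, in particular, to countable chains of $\kappa^+$-embeddings in the sense of \cite{BR}.

\begin{prop}
Let $M_0\subseteq M_1\subseteq\cdots$ be a chain of $\LL_{\kappa^+\kappa}$-elementary extensions, with union $M$. Then each inclusion $M_n\subseteq M$ preserves all formulas of $\Lci$.
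\end{prop}

Indeed, let $\C=(M_n)_n$. Induction on $\psi\in\LL_{\kappa^+\kappa}$ shows that $(M,\C)\models\psi(\bar a)$ if and only if $M_n\models\psi(\bar a)$, for all $n$ and all $\bar a$ in $M_n$. For $\psi\in\Lci$, the chain can be dropped. \qed

\medskip
Recall Shelah's logic from \cite[\S2]{Sh1}; see also \cite{Sh2}. Let $\mu$ be an infinite cardinal and $\alpha<\mu^+$. The game $G_{\mu,\alpha}(M,N)$ is played in rounds $n=0,1,\dots$. In round $n$, player~I picks an ordinal $\beta_n$, subject to $\alpha>\beta_0>\beta_1>\cdots$. He also picks one of the two structures and at most $\mu$ of its elements. Player~II assigns a deadline in $\omega$ to each newly picked element. She then extends the partial isomorphism built so far, so that it covers the elements picked in that structure whose deadline is at most $n$. The first player who cannot move loses.

Let $\lambda=\beth_\lambda$. A class $K$ is definable in $\LL^1_\lambda$ if there are $\mu<\lambda$ and $\alpha<\mu^+$ with the following property: membership in $K$ depends only on a signature of size at most $\mu$, and $M\in K\Leftrightarrow N\in K$ whenever II has a winning strategy in $G_{\mu,\alpha}(M,N)$ for that signature.

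\begin{thm}\label{shelah}
Let $\lambda=\beth_\lambda$. For a class $K$ of structures, the following are equivalent:
\begin{enumerate}
\item $K$ is definable in $\LL^1_\lambda$;
\item $K$ is defined by a chain independent sentence of $\LL_{\mu\mu}$, for some $\mu<\lambda$;
\item $K$ is defined by a normal sentence of $\LL_{\kappa^+\kappa}$, for some strong limit $\kappa<\lambda$ of cofinality $\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
The cardinals $\kappa$ in (3) are cofinal in $\lambda$. So (2) and (3) are equivalent by Prop.~\ref{someall} and Cor.~\ref{normal}.

(1)$\Rightarrow$(3): Let $\mu$ and $\alpha$ witness (1), and assume that the signature has size at most $\mu$. Up to equivalence, there are fewer than $\lambda$ formulas of $\LL_{\infty\mu^+}$ of quantifier rank at most $\alpha$. Choose a strong limit $\kappa<\lambda$ of cofinality $\omega$ above their number and above $\mu$. Write $A\prec M$ if $A$ is a substructure of $M$ and the inclusion preserves these formulas. Closing under witnesses $\mu^+$ times shows that every small subset of $M$ is contained in a small $A\prec M$.

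If $A\prec M$, then II wins $G_{\mu,\alpha}(A,M)$. She also wins $G_{\mu,\alpha}(A_0,A)$ whenever $A$ is the union of a chain $A_0\prec A_1\prec\cdots$. This is Shelah's union lemma \cite[2.11]{Sh1}, and the strategy is as follows. She gives each element of $A$ a deadline $m$ such that the element lies in $A_m$. Then the elements of $A$ that are due in any round lie in a single $A_m$. So she can ensure that, after round $n$, her map sends a tuple of $A_0$ to a tuple of some $A_m$ that satisfies, in $A_m$, the same formulas of rank at most $\beta_n$.

It follows that a structure of size at most $\kappa$ belongs to $K$ if and only if it is the union of a chain $A_0\prec A_1\prec\cdots$ of small structures with $A_0\in K$. By Lemma~\ref{codes}$(ii)$, this means that it is isomorphic to some $M_x$ for which a subsequence of $\C_x$ is such a chain. Whether one term of $\C_x$ lies in $K$, or is $\prec$ another term, depends only on a small set of coordinates of $x$. So the members of $K$ of size at most $\kappa$ form an analytic class, by Lemma~\ref{codes}$(iii)$. The same applies to the complement of $K$. Let $\Theta$ be a normal sentence separating these two classes.

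Now let $M$ be arbitrary. Apply Lemma~\ref{LS} with $\Theta\in\F$, taking $F_n(S)$ to be a small $A\prec M$ that contains $S$. The resulting $M'$ agrees with $M$ on $\Theta$. It is the union of a chain of structures $A_n\prec M$, so $M'\in K$ if and only if $M\in K$. Since $|M'|\leq\kappa$, the sentence $\Theta$ defines $K$.

(3)$\Rightarrow$(1): Let $\phi\in\Lci$ define $K$. We show that $\mu=\kappa$ and some $\alpha<\kappa^+$ witness (1). The argument follows the proof of Lindstr\"om's theorem. If there is no such $\alpha$, then for each $\alpha<\kappa^+$ there are $M_\alpha\models\phi$ and $N_\alpha\models\neg\phi$, and a winning strategy $s_\alpha$ for II in $G_{\kappa,\alpha}(M_\alpha,N_\alpha)$.

Choose a regular $\chi>\kappa^+$ such that $H(\chi)$ contains these objects. Let $H_\alpha$ be $(H(\chi),\in)$ expanded by
\begin{itemize}
\item constants for $\alpha$, $\kappa$, $M_\alpha$, $N_\alpha$, $s_\alpha$ and the symbols of $\phi$;
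\item predicates $P$ and $Q$ for the universes of $M_\alpha$ and $N_\alpha$, and symbols for the relations of these two structures;
\item the order $<$ on $\alpha$.
\end{itemize}
Add constants $c_n$, $n<\omega$. Let $\Psi\in\Lci$ be the conjunction of the following:
\begin{itemize}
\item all first-order sentences that are true in every $H_\alpha$;
\item $\phi$ holds in the structure on $P$, and $\neg\phi$ holds in the structure on $Q$;
\item $c_n\subseteq c_{n+1}$ and $|c_n|\leq\kappa$ for each $n$, and $\forall x\bigvee_n x\in c_n$;
\item every natural number is one of $0,1,2,\dots$.
\end{itemize}
Apply Lemma~\ref{LS} to $H_\alpha$, with $\F$ containing all first-order formulas and the sentences in the second item. Choose the $F_n$ so that $S_n\in S_{n+1}$ and so that the union of the $S_n$ contains $\alpha$ as a subset. Interpreting $c_n$ as $S_n$, we get a model of $\Psi$ of size at most $\kappa$ in which $<$ has order type $\alpha$.

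By Prop.~\ref{bound}, some model $H$ of $\Psi$ has an infinite descending sequence $\beta_0>\beta_1>\cdots$. Play the game inside $H$. In round $n$, let I pick $\beta_n$, together with $c_n\cap P$ if $n$ is even and $c_n\cap Q$ if $n$ is odd. Let II follow her strategy. Each finite part of this play is a legal position in $H$. Every element of $P$ or $Q$ is picked at some point, and receives a standard deadline. So the union of II's maps is an isomorphism between the structures on $P$ and on $Q$. But one satisfies $\phi$ and the other does not.
\end{proof}

\section{Uncountable cofinality}\label{uncountable}
It remains to ask whether Malitz's theorem for $\LL_{\lambda^+\omega}$ comes from an intermediate logic at other cardinals $\lambda$. Here a \textsl{logic} is only assumed to be invariant under isomorphism and renaming, and to be closed under negation, conjunction and quantification over an element. Interpolation is needed only in its single-sorted form.

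\begin{lemma}\label{char}
Suppose that $\cf\lambda>\omega$ and that $\lambda^+$ is not inaccessible in $L$. If a logic $\LL$ contains $\LL_{\lambda^+\omega}$ and has interpolation, then there is a satisfiable sentence of $\LL$ in all of whose models $<$ orders the universe in type $\lambda^+$.
\end{lemma}

\begin{proof}
First, there is a sentence $W$ of $\LL_{\lambda^+\omega}$ whose models have as their $<$-reducts exactly the well-orders with type in $[\lambda,\lambda^+]$. It says that $<$ is a linear order and that constants $c_i$, $i<\lambda$, list its first $\lambda$ elements. For each $x$ other than $c_0$, it says that a function $e(x,-)$ maps the $c_i$ onto the predecessors of $x$. Finally, for $i,j<\xi<\lambda$, it says that
\[ e(x,c_i)<e(x,c_j)\;\Longrightarrow\;f(x,c_\xi,c_i)<f(x,c_\xi,c_j), \]
where the values of $f$ are among the constants. Such an $f$ exists on a well-order, since a well-ordered set of size less than $\lambda$ embeds into $\lambda$. Conversely, since $\cf\lambda>\omega$, the indices of a descending $\omega$-sequence below $x$ would be bounded by some $\xi<\lambda$. Then $f$ would produce a descending sequence of ordinals.

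By assumption, $\lambda^+$ is a successor cardinal in $L$. So there is $A\subseteq\lambda$ such that $\lambda^+$ is the successor of $\lambda$ in $L[A]$. For $\lambda\leq\delta<\lambda^+$, let $r_\delta$ be the $L[A]$-least subset of $\lambda$ that codes a well-order of $\lambda$ of type $\delta$. The map $\delta\mapsto r_\delta$ is injective.

Let $K_1$ be the class of structures isomorphic to some $(\delta,<,i)$ with $i\in r_\delta$. Let $K_0$ be defined in the same way with $i\in\lambda\setminus r_\delta$. Each of these classes consists of the reducts of the models of a sentence of $\LL_{\lambda^+\omega}$. The sentence says that the universe has size $\lambda$ and carries a model of $\mathrm{ZFC}^-+V=L[A]$, in which $\lambda$, its elements and $A$ are named. It says that this model is well-founded, by way of a rank function into an auxiliary order that satisfies $W$. And it says that $<$ is isomorphic to an ordinal $\delta$ which has cardinality $\lambda$ in the model, and for which the model believes the required statement about $r_\delta$. Such a model is isomorphic to some $L_\gamma[A]$, so it computes $r_\delta$ correctly.

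By interpolation, there is a formula $\psi(x)$ of $\LL$, in the signature $\{<\}$, such that
\[ (\delta,<)\models\psi(i)\iff i\in r_\delta\qquad\text{for }i<\lambda\leq\delta<\lambda^+. \]
Put $r=\{i<\lambda\mid(\lambda^+,<)\models\psi(i)\}$. Let $\delta_0$ be the ordinal with $r_{\delta_0}=r$ if there is one, and let $\delta_0=\lambda$ otherwise. For $i<\lambda^+$, let $o_i(x)$ be the formula of $\LL_{\lambda^+\omega}$ which says that the predecessors of $x$ have order type $i$. Consider the sentence
\[ W\;\wedge\;\exists x\,o_{\delta_0}(x)\;\wedge\;\forall x\Big(\bigvee_{i<\lambda}o_i(x)\to\big(\psi(x)\leftrightarrow\bigvee_{i\in r}o_i(x)\big)\Big). \]
It holds in an expansion of $(\lambda^+,<)$. Any model has an order type $\delta$ with $\delta_0<\delta\leq\lambda^+$. If $\delta<\lambda^+$, then $r_\delta=r$, and so $\delta=\delta_0$, which is impossible.
\end{proof}

\begin{lemma}\label{trees}
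For every infinite $\lambda$ there are $\LL_{\infty\lambda^+}$-equivalent trees $T_0$ and $T_1$ of size $\lambda^+$, such that $T_0$ is a union of $\lambda$ antichains and $T_1$ contains a subset of order type $\lambda^+$.
\end{lemma}

\begin{proof}
For $i<\lambda^+$ put $\ell_0(i)=i+1$ and $\ell_1(i)=\lambda^+$. Let $T_b$ consist of the finite sequences of pairs $(i,\xi)$ with $i<\lambda^+$ and $\xi<\ell_b(i)$. For $s\in T_b$ and $i<\lambda^+$, call $\{s^\frown(i,\xi)\mid\xi<\ell_b(i)\}$ a \textsl{segment at $s$}. The tree order is generated by ordering each segment at $s$ according to $\xi$ and placing it above $s$.

The segments of $T_1$ have type $\lambda^+$. In $T_0$, choose an injection of each segment into $\lambda$. Distinct comparable nodes of the same length lie in one segment. So the nodes with a given length and a given value form an antichain.

Call a subset of $T_b$ \textsl{good} if it is non-empty, downward closed and of size at most $\lambda$, and if its intersection with each segment is empty or has a largest element. Every set of at most $\lambda$ nodes lies in a good set. By Karp's theorem, cf.\ \cite[\S2]{BR}, it suffices to show that the order isomorphisms between good sets have the back-and-forth property. The map between the two roots is one of them.

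Let $f:X\to Y$ be such an isomorphism, in either direction, and let $X'\supseteq X$ be good. Split $X'\setminus X$ into its non-empty intersections with segments. Each piece is well-ordered, has size at most $\lambda$, and has a largest element. Its least element has an immediate predecessor $p$, which lies in $X$ or is a shorter sequence in $X'$. By recursion on length, extend $f$ by mapping each piece onto an initial part of a segment at $f(p)$ that is long enough and not yet used. There are $\lambda^+$ segments to choose from. The result is an isomorphism of $X'$ onto a good set.
\end{proof}

\begin{thm}\label{optimal}
Suppose that $\cf\lambda>\omega$ and that $\lambda^+$ is not inaccessible in $L$. Then every logic with interpolation that contains $\LL_{\lambda^+\omega}$ distinguishes two $\LL_{\infty\lambda^+}$-equivalent structures.
\end{thm}

\begin{proof}
Let $\phi$ be the conjunction of the sentence of Lemma~\ref{char} with the statement that a function $f$ is strictly increasing from $<$ to a partial order $\lhd$. Let $\phi'\in\LL_{\lambda^+\omega}$ say that $\lambda$ new predicates cover the universe and are $\lhd$-antichains. Then $\phi\models\neg\phi'$. The tree $T_1$ expands to a model of $\phi$, and $T_0$ expands to a model of $\phi'$. So an interpolant, in the signature $\{\lhd\}$, is true in $T_1$ and false in $T_0$.
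\end{proof}

\begin{cor}
Assume $V=L$, and let $\lambda$ be an infinite cardinal. The following are equivalent:
\begin{enumerate}
\item some logic between $\LL_{\lambda^+\omega}$ and $\LL_{\lambda^+\lambda}$ has interpolation;
\item some logic between $\LL_{\lambda^+\omega}$ and $\LL_{\infty\lambda^+}$ has interpolation;
\item $\cf\lambda=\omega$.
\end{enumerate}
\end{cor}

Indeed, (2) implies (3) by Theorem~\ref{optimal}. Under GCH every singular cardinal is a strong limit, so (3) implies (1) by Theorem~\ref{craig}, or by \cite{LE} if $\lambda=\omega$. \qed

\medskip
We do not know whether large cardinals can make (2) true at some cardinal of uncountable cofinality. Nor do our arguments decide (2) for an uncountable $\lambda$ of cofinality $\omega$ that is not a strong limit.

\end{document}
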